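\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\mf}{\mathfrak}
\newcommand{\tG}{\widetilde G}

\begin{document}

\title[Heat kernels on Lie groups]{Two-sided heat kernel estimates on Lie groups of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove matching upper and lower bounds, at all points and all large times, for the heat kernel of any left-invariant sub-Laplacian on any connected Lie group of exponential volume growth. The group need not be unimodular, amenable, linear or simply connected. The modular function and the bottom of the spectrum enter the bounds exactly, and the logarithm of the remaining factor is determined up to a multiplicative constant. In Varopoulos' class NB this logarithm is expressed by the distance and the norm of the adjoint representation. In class B it involves the inner distances of a family of domains defined by the roots, and it can be non-Gaussian in the whole range of moderate deviations. As applications we obtain two-sided estimates on all homogeneous Riemannian manifolds of exponential growth, and for Green functions at the bottom of the spectrum in class B.

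\medskip
\noindent 2020 \emph{MS Classification}: 22E30, 35K08, 58J35, 60J60.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected real Lie group and let $X_1,\dots,X_n$ be left-invariant vector fields generating its Lie algebra $\mf g$. The sub-Laplacian $L=-\sum_i X_i^2$ is self-adjoint in $L^2(G,dg)$, where $dg$ is a right Haar measure, and
\[
e^{-tL}f(x)=\int_G p_t(x,y)f(y)\,dy,\qquad t>0,
\]
with a smooth, positive and symmetric kernel. Put $\delta(g)=\det\Ad g$. By left invariance,
\begin{equation}\label{eq:h}
p_t(x,y)=\big(\delta(x)\delta(y)\big)^{-1/2}h_t(x^{-1}y),\qquad\text{where}\quad h_t(g):=\delta(g)^{1/2}p_t(e,g).
\end{equation}
We write $\lambda$ for the bottom of the spectrum of $L$, $d$ for the control distance of the fields $X_i$, and $|g|=d(e,g)$.

Our aim is to bound $h_t(g)$ from above and from below by one expression, in which only constants are allowed to change.

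For bounded times, Gaussian bounds do this on every group \cite{Var90,VSC}. They hold for all times when $G$ has polynomial volume growth, by the work of Varopoulos and Saloff-Coste \cite{Var88,SC90,VSC}. Every other connected Lie group has exponential growth \cite{Gui73,Jen}, and for such groups the general theory describes the \emph{diagonal} value $h_t(e)$. Varopoulos \cite{Var96,VarBook} divided the groups into two algebraic classes. In class B the function $e^{\lambda t}h_t(e)$ decays like $\exp(-ct^{1/3})$, and in class NB it decays polynomially. For the exponent $1/3$ see also Alexopoulos \cite{Ale} and Hebisch \cite{Heb}.

Away from the diagonal, these upper bounds can be supplemented with a factor $\exp(-c|g|^2/t)$, see Mustapha \cite{Mus} and Dungey \cite{Dun}. The resulting estimates are not two-sided on any group of exponential growth (Remark \ref{rem:old}). Very precise two-sided bounds are known where spherical analysis applies: on hyperbolic spaces \cite{DM}, Damek--Ricci spaces \cite{ADY} and noncompact symmetric spaces \cite{AJ,AO}. There are also off-diagonal results for special walks on lamplighter groups, due to Revelle \cite{Rev} and Brofferio and Woess \cite{BW}. As far as we know, the problem of two-sided estimates on general groups of exponential growth has remained open, even for solvable unimodular groups.

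Theorems \ref{th:upper} and \ref{th:lower} solve this problem, up to constants in the exponent, for all such groups and all operators $L$. The answer is not always a product of a function of $t$, a function of $g$ and a Gaussian factor. For instance, on a five-dimensional solvable unimodular group we find central elements $g$ for which, for large $t$,
\[
-\log h_t(g)\asymp t^{1/3}+\Big(\frac{|g|^4}{t}\Big)^{1/3}+\frac{|g|^2}{t}.
\]
The middle term dominates whenever $\sqrt t\ll|g|\ll t$.

Section \ref{sec:results} contains the statements and an outline of the argument, and Section \ref{sec:prelim} the preliminaries. The two bounds are proved in Sections \ref{sec:upper} and \ref{sec:lower}. Section \ref{sec:appl} treats homogeneous manifolds, Green functions and examples.

\subsection*{Notation}
The letters $c,C$ denote positive constants which may change from line to line. They depend only on $G$, the fields $X_i$ and the auxiliary choices fixed below. We write $f\asymp f'$ if $cf\le f'\le Cf$. Open balls are denoted by $B(x,r)$. Lengths of horizontal curves and Lipschitz constants refer to the control distance.

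\section{Presentation of results}\label{sec:results}

Let $\mf r$ be the radical of $\mf g$, and let $\mf s=\mf n\oplus\mf a\oplus\mf k$ be an Iwasawa decomposition of a Levi subalgebra, with the compact ideals included in $\mf k$. The algebra $\mf q=\mf r\oplus\mf n\oplus\mf a$ is solvable. Let $Q$ and $K$ be the analytic subgroups of the universal cover $\tG$ corresponding to $\mf q$ and $\mf k$. Then $(q,k)\mapsto qk$ is a diffeomorphism of $Q\times K$ onto $\tG$. The group $K$ need not be compact, but $\Ad K$ is, because a connected linear semisimple group has finite centre. We fix an $\Ad K$-invariant Euclidean norm on $\mf g$ and put
\[
\ell(g):=\log\max\big\{\|\Ad g\|,\|\Ad g^{-1}\|\big\}.
\]

By Lie's theorem, $\Ad Q$ is triangular in a basis of $\mf q_{\mathbb C}$. The logarithms of the moduli of the diagonal entries are homomorphisms $\alpha:Q\to\R$, which we call the \emph{roots}. One of them is zero. We extend them by $\alpha(qk)=\alpha(q)$. They then descend to $G$, see Subsection \ref{subsec:diff}.

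The group $G$ has exponential growth exactly when some root is nonzero \cite{Gui73,Jen}, and \emph{we assume this throughout}. As in \cite{Var96}, $G$ is of \emph{class B} if $0$ is a convex combination of nonzero roots, and of \emph{class NB} otherwise. Define
\[
\omega(g):=\max_\alpha\alpha(g)\ge0,\qquad \Omega_R:=\{g\in G:\omega(g)<R\}.
\]
Let $d_R(g)\in[0,\infty]$ be the infimum of the lengths of horizontal curves which join $e$ to $g$ inside $\Omega_R$. For $t\ge1$ we set
\begin{equation}\label{eq:Phi}
\Phi(t,g):=
\begin{cases}
\displaystyle \ell(g)+\log(2+t)+\frac{|g|^2}{t} & \text{in class NB},\\[3mm]
\displaystyle \ell(g)+\inf_{R\ge1}\Big(R+\frac{t}{R^2}+\frac{d_R(g)^2}{t}\Big) & \text{in class B}.
\end{cases}
\end{equation}

\begin{theorem}\label{th:upper}
There are $c,C>0$ such that for all $t\ge2$ and $g\in G$,
\[
h_t(g)\le C\,e^{-\lambda t}\,e^{-c\,\Phi(t,g)}.
\]
\end{theorem}

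\begin{theorem}\label{th:lower}
There is $C>0$ such that for all $t\ge2$ and $g\in G$,
\[
h_t(g)\ge e^{-\lambda t}\,e^{-C\,\Phi(t,g)}.
\]
\end{theorem}

\subsection*{The shape of the estimates}
The three terms under the infimum are three costs paid by a path from $e$ to $g$. If some root reaches the level $R$ along the path, then the endpoint is spread over a set of size at least $e^R$, and this costs $R$. Keeping all roots below $R$ costs $t/R^2$ in class B, where $\Omega_R$ lies in a slab. Finally, such a path has to travel to $g$ inside $\Omega_R$, which costs $d_R(g)^2/t$. In class NB all nonzero roots can be made very negative at once, and the confinement costs only $\log t$.

\subsection*{Outline of the proofs}
We first remove $\lambda$ by a ground state transform which leaves a $Q$-invariant diffusion. This reduction to the solvable group $Q$, and the principle that the roots act as walls for the diffusion, are due to Varopoulos \cite{Var96,VarBook}. For the upper bound we split the kernel at an exit time, and for the lower bound we keep only confined paths. This scheme is also used for Schr\"odinger kernels with confining potentials, see e.g.\ Baraniewicz and Kaleta \cite{BK}.

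The main step of the upper bound is Lemma \ref{lem:spread}, a packing argument which shows that paths leaving $\Omega_R$ contribute at most about $e^{-R}$. We then choose $R$ in terms of the unknown value $h_t(g)$ itself.

For the lower bound we pass to the quotient by the exponential radical of $Q$, which has polynomial growth, and force the diffusion through a tube there. Confinement ensures that the error left in the exponential radical has coordinates at most $e^{C\Phi}$. By the distortion estimate of Guivarc'h \cite{Gui80} and Osin \cite{Osi}, such an error has length at most $C\Phi$, so it can be removed at cost $C\Phi$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Local estimates}
We use the following classical facts, see \cite{Bon,Var90,VSC}. The metric $d$ is proper and geodesic, and the left Haar measure of $B(x,r)$ is at most $Ce^{Cr}$. Give $G$ the left-invariant Riemannian metric defined by our norm. A curve of Riemannian length $T$ can be replaced by a horizontal curve in its $C$-neighbourhood, with the same endpoints and of length at most $C(1+T)$.

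For each $r\ge1$ there is $C_r$ such that nonnegative solutions of $(\partial_s+L)v=0$ in $(0,\infty)\times B(x,2r)$ satisfy the local Harnack inequality
\begin{equation}\label{eq:harnack}
v(s,x)\le C_r\,v(s+1,y),\qquad s\ge1,\ y\in B(x,r).
\end{equation}
The small-time Gaussian bounds and the semigroup property give
\begin{equation}\label{eq:local}
h_s(g)\le Ce^{-c|g|^2}\quad(s\le2,\ |g|\ge1),\qquad\quad h_s(g)\ge e^{-C(s+|g|^2/s)}\quad(s\ge1).
\end{equation}

The function $\ell$ is subadditive, $\ell(g^{-1})=\ell(g)$, and $\ell=0$ on $K$. With $\omega^*(g):=\max_\alpha|\alpha(g)|$ we have
\[
\omega(g)\le\omega^*(g)\le\ell(g)\le C|g|.
\]

\subsection{The ground state diffusion}\label{subsec:diff}
Let $Z$ be the intersection of $K$ with the centre of $\tG$. It is discrete, and $K/Z\cong\Ad K$ is compact. Write $\Ad(k)X_i=A_i(k)+B_i(k)$ with $A_i(k)\in\mf q$ and $B_i(k)\in\mf k$. In the coordinates $(q,k)$,
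\begin{equation}\label{eq:fields}
X_i=A_i(k)+B_i,
\end{equation}
where $A_i(k)$ acts as a left-invariant field on $Q$, and $B_i$ is the field $k\mapsto B_i(k)k$ on $K$. The coefficients are functions on $K/Z$, so they are bounded. Hence the two components of a horizontal curve of length $T$ have Riemannian length at most $CT$, and the roots are Lipschitz.

Let $\sigma$ be the sum of the roots, counted with multiplicity, and let $\chi=(e^{\sigma}/\delta)^{1/2}$. A left Haar measure of $\tG$ is $d_lq\,dk$, and $d_rq=e^{\sigma}d_lq$. Therefore $dg=\chi^{-2}d_rq\,dk$. The function $b_i=X_i\log\chi$ depends only on $kZ$. Left-invariant fields have zero divergence for right Haar measure, so $B_i$ has divergence $2b_i$ for $dk$. Thus $B_i+b_i$ is skew-symmetric in $L^2(K/Z)$, and for functions $\psi$ on $K/Z$,
\[
L(\chi\psi)=-\chi\sum_i(B_i+b_i)^2\psi .
\]
The fields $B_i$ satisfy H\"ormander's condition on the compact connected manifold $K/Z$. So the lowest eigenvalue $\lambda_0\ge0$ of $-\sum_i(B_i+b_i)^2$ is simple and has a smooth eigenfunction $\psi>0$. Put $\varphi=\chi\psi$. Then $L\varphi=\lambda_0\varphi$, and $\log\varphi$ is Lipschitz.

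These functions descend to $G$. Indeed, a central element $q_0k_0$ of $\tG$ acts by $(q,k)\mapsto(qq_0,k_0k)$. Since $\Ad q_0=\Ad k_0^{-1}$ is orthogonal, this action preserves the roots and $\chi$. It also preserves the $X_i$, hence the $B_i$ and $b_i$, and hence $\psi$, by simplicity.

Let $(\xi_t,\pr_x)$ be the diffusion, on $G$ or on $\tG$, with generator
\[
\mathcal L=-\varphi^{-1}(L-\lambda_0)\varphi=\sum_i(X_i+c_i)X_i,\qquad c_i:=2b_i+2B_i\log\psi .
\]
Note that $c_i$ is the divergence of $B_i$ for $\psi^2dk$. The $c_i$ are bounded and depend only on $kZ$, so $\xi$ is conservative and invariant under left translations by $Q$. Inequality \eqref{eq:harnack} holds for solutions of $\partial_sv=\mathcal Lv$ as well. The diffusion is symmetric with respect to $m=\varphi^2dg=\psi^2e^{\sigma}d_lg$, and
\[
m(B(x,1))\asymp e^{\sigma(x)},\qquad m(B(e,r))\le Ce^{Cr}.
\]
By \eqref{eq:h}, its transition density with respect to $m$ satisfies
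\begin{equation}\label{eq:pi}
\pi_t(x,y)=\frac{e^{\lambda_0t}p_t(x,y)}{\varphi(x)\varphi(y)}\asymp e^{-(\sigma(x)+\sigma(y))/2}\,u_t(x^{-1}y),\qquad u_t:=e^{\lambda_0t}h_t .
\end{equation}

We prove both theorems with $\lambda_0$ in place of $\lambda$. Since $\Phi(t,e)=o(t)$ and $t^{-1}\log p_t(e,e)\to-\lambda$, it then follows that $\lambda_0=\lambda$.

\subsection{Quotients of polynomial growth}\label{subsec:quot}
Let $P$ be a quotient Lie group of $Q$ of polynomial growth, and let $M=P\times K$ or $M=P\times(K/Z)$. By \eqref{eq:fields}, the $X_i$ project to H\"ormander fields $\bar X_i$ on $M$, with control distance $\bar d$. The divergence of $\bar X_i$ for $\bar m=dp\,\psi^2dk$ is $c_i$. So the diffusion on $\tG$ projects to the symmetric diffusion $\bar\xi$ with Dirichlet form $\sum_i\int|\bar X_if|^2d\bar m$.

The group $P\times Z$, respectively $P$, acts properly and cocompactly on $M$, preserving $\bar X_i$ and $\bar m$. Hence volume doubling \cite{NSW} and the Poincar\'e inequality \cite{Jer} hold uniformly on balls of bounded radius. Moreover, $M$ is roughly isometric to a Lie group $P\times\R^j$ of polynomial growth, where both properties hold at all scales. By their stability under rough isometries \cite{CSC,BBK}, they hold at all scales on $M$. Therefore \cite{SC92,Stu} the transition density of $\bar\xi$ is bounded above and below by expressions of the form
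\[
\frac{C}{\bar m(B(x,\sqrt s))}\exp\big(-c\,\bar d(x,y)^2/s\big),\qquad s>0 .
\]
We need two standard consequences, valid for all $r>0$:
\begin{align}
\pr_x\big(\bar\xi_s\in B(y,r)\big)&\ge c\qquad\text{if }\ \bar d(x,y)\le4r,\ \ r^2/6\le s\le3r^2,\label{eq:G1}\\
\pr_x\Big(\sup_{v\le s}\bar d(x,\bar\xi_v)>r\Big)&\le Ce^{-cr^2/s}.\label{eq:G2}
\end{align}
For a nonzero root $\alpha$ take $P=Q/\ker\alpha\cong\R$ and $M=P\times(K/Z)$. The density is then at most $Ct^{-1/2}$ for $t\ge1$, so
\begin{equation}\label{eq:G3}
\pr_x\big(|\alpha(\xi_t)|\le r\big)\le Cr/\sqrt t,\qquad x\in G,\ \ r,t\ge1 .
\end{equation}

\subsection{Geometry of the group $Q$}\label{subsec:geom}
Let $\mf u=[\mf q,\mf q]$. It is the Lie algebra of a closed, simply connected nilpotent group $U=\exp\mf u$, on which all roots vanish. For $W\in\mf u$ the operator $\ad W$ is nilpotent on $\mf g$, by Lie's theorem. Thus $\Ad\exp(\pm W)$ and $\ad W$ are fixed polynomials of each other, and
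\begin{equation}\label{eq:unip}
1+\ell(\exp W)\asymp\log\big(2+\|\ad W\|\big),\qquad W\in\mf u .
\end{equation}

For matrices $N$ of a given size, $\|e^N\|$ is at most $C(1+\|N\|)^C$ times the spectral radius of $e^N$. The logarithms of the moduli of the eigenvalues of $\Ad q$ on $\mf g/\mf q\cong\mf s/(\mf n\oplus\mf a)$ are zero or negatives of roots. Hence
\begin{equation}\label{eq:expY}
\ell(\exp Y)\le\omega^*(\exp Y)+C\log\big(2+\|Y\|\big),\qquad Y\in\mf q .
\end{equation}

Let $\mf c$ be a Cartan subalgebra of $\mf q$. It is nilpotent, and $\mf q=\mf c+\mf u$. Fix a subspace $\mf v\subset\mf c$ complementary to $\mf u$. Since $Q/U$ is a vector group, every $g\in\tG$ has a unique representation
\[
g=\exp W(g)\,\exp Y(g)\,k,\qquad W(g)\in\mf u,\ \ Y(g)\in\mf v,\ \ k\in K .
\]

Grouping the generalized weight spaces of $\mf c$ by the real parts of the weights, we get $\mf q=\bigoplus_\alpha\mf q_\alpha$, where $\alpha$ runs over the distinct roots and $[\mf q_\alpha,\mf q_\beta]\subset\mf q_{\alpha+\beta}$. The subalgebra $\mf e$ generated by the $\mf q_\alpha$ with $\alpha\ne0$ is an ideal of $\mf q$ contained in $\mf u$. The group $E=\exp\mf e$ is the \emph{exponential radical}. All roots of $Q/E$ vanish, so $Q/E$ has polynomial growth \cite{Gui73,Jen}. The next lemma is due to Guivarc'h \cite{Gui80} and Osin \cite{Osi}; we include the short proof.

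\begin{lemma}\label{lem:dist}
For $W\in\mf e$ we have $|\exp W|\le C\log(2+\|W\|)$.
\end{lemma}

\begin{proof}
Let first $W\in\mf q_\alpha$, $\alpha\ne0$, and choose $A\in\mf c$ with $\alpha(\exp A)=-1$. Then
\[
\exp W=\exp(-vA)\exp\big(e^{v\ad A}W\big)\exp(vA),
\]
and the middle factor is bounded for $v=C\log(2+\|W\|)$. This proves the claim for such $W$.

We now use downward induction along the lower central series $\mf e^j$ of $\mf e$. The space $\mf e^j/\mf e^{j+1}$ has a basis of brackets $[Y_1,[Y_2,\dots,Y_j]]$ of vectors from the spaces $\mf q_\alpha$, $\alpha\neq0$. The corresponding group commutator of $\exp sY_1,\exp Y_2,\dots,\exp Y_j$ has length at most $C\log(2+|s|)$. Its logarithm is a polynomial in $s$ which equals $s[Y_1,[Y_2,\dots,Y_j]]$ modulo $\mf e^{j+1}$. So for $W\in\mf e^j$ the element $\exp W$ is a product of a bounded number of such commutators, with $|s|\le C\|W\|$, and of $\exp W'$, where $W'\in\mf e^{j+1}$ and $\|W'\|\le C(1+\|W\|)^C$.
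\end{proof}

\begin{lemma}\label{lem:coord}
Let $g\in\tG$, $R\ge1$, $d_R(g)<\infty$ and $\Lambda=R+\log(2+d_R(g))$. Then
\[
\|W(g)\|\le e^{C\Lambda}\qquad\text{and}\qquad\ell(g)\le\omega^*(g)+C\Lambda .
\]
The second inequality also holds for $g\in G$.
\end{lemma}

\begin{proof}
Let $T=2+d_R(g)$, and let $q(s)k(s)$, $0\le s\le T$, be a horizontal curve of speed at most $1$ from $e$ to $g$ in $\Omega_R$. Write $q^{-1}q'=w+y$ with bounded $w(s)\in\mf u$ and $y(s)\in\mf v$. Then $q=\eta\beta$, where the curves $\beta$ in $\exp\mf c$ and $\eta$ in $U$ start at $e$ and solve
\[
\beta^{-1}\beta'=y,\qquad\eta^{-1}\eta'=\Ad(\beta)w .
\]
In a simply connected nilpotent group, exponential coordinates are polynomially bounded by the Riemannian distance from $e$. Hence $\beta(s)=\exp Y_1(s)$ with $Y_1(s)\in\mf c$ and $\|Y_1(s)\|\le T^C$. The spectral radius of $\Ad\beta(s)$ on $\mf q$ is $e^{\omega(q(s))}<e^R$, so its norm on $\mf q$ is at most $e^RT^C$. Thus $\eta$ has Riemannian length at most $e^{C\Lambda}$, and $\|\log\eta(T)\|\le e^{C\Lambda}$.

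The vector $Y(g)$ is the $\mf v$-component of $Y_1(T)$. By the Campbell--Hausdorff formula in $\mf c$, we have $\beta(T)=\exp W_1\exp Y(g)$ with $W_1\in\mf u$ and $\|W_1\|\le T^C$. The same formula in $\mf u$ gives $\|W(g)\|\le e^{C\Lambda}$. The bound for $\ell$ follows from \eqref{eq:unip} and \eqref{eq:expY}. For $g\in G$ we lift the curve.
\end{proof}

\section{The proof of the upper bound}\label{sec:upper}

Let $\tau_R$ be the exit time of $\xi$ from $\Omega_R$, and let $\pi^R_t$ be the density of the diffusion killed at $\tau_R$. Theorem \ref{th:upper} will follow from three lemmas. The first one deals with the paths which leave $\Omega_R$, and the other two with the paths which do not.

\begin{lemma}\label{lem:spread}
Let $x,y\in G$ and $s>0$. If $s\ge1$ or $d(x,y)\ge1$, then
\[
\pi_s(x,y)\le Ce^{-\sigma(y)}\exp\Big(-\max_\alpha\big(\alpha(x)-\alpha(y)\big)\Big).
\]
\end{lemma}

\begin{proof}
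For $s<1$ this follows from \eqref{eq:local} and \eqref{eq:pi}, since the roots are Lipschitz. Let $s\ge1$. Choose lifts $q_xk_x$ and $q_yk_y$ of $x$ and $y$, and put $q=q_y^{-1}q_x$. The maximum in the statement is $\omega(q)$.

Take $Y\in\mf u$ with $\|Y\|\le1$, and let $\eta_v=\exp(v\Ad(q_x)Y)\in G$. For $0\le v\le1$,
\[
d(x,\eta_v^{-1}x)=\big|\exp\big(-v\Ad(k_x^{-1})Y\big)\big|\le C .
\]
Applying \eqref{eq:harnack} in each variable, we get $\pi_s(x,y)\le C\pi_{s+2}(\eta_v^{-1}x,y')$ for $y'\in B(y,1)$. We integrate in $y'$ and use the $Q$-invariance of $\xi$:
\begin{equation}\label{eq:pack}
e^{\sigma(y)}\pi_s(x,y)\le C\,\pr_x\big(\xi_{s+2}\in B(\eta_vy,1)\big),\qquad0\le v\le1 .
\end{equation}

If $B(\eta_vy,1)$ and $B(\eta_{v'}y,1)$ meet, then $|y^{-1}\eta_{v-v'}y|\le2$, and so $\ell\big(\exp((v-v')\Ad(q)Y)\big)\le C$. By \eqref{eq:unip} this forces
\[
|v-v'|\,N(Y)\le C,\qquad\text{where}\quad N(Y):=\big\|\ad\big(\Ad(q)Y\big)\big\| .
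\]
Hence at least $\max\{1,cN(Y)\}$ of the balls in \eqref{eq:pack} are pairwise disjoint. Summing over them gives
\[
e^{\sigma(y)}\pi_s(x,y)\le C/\max\{1,N(Y)\}.
\]

This is enough if $\omega(q)=0$. Otherwise, let $\mf z$ be the intersection of $\mf u$ with the centre of $\mf g$. The operator $\Ad q$ is trivial on $\mf q/\mf u$ and on $\mf z$, so its spectral radius on $\mf u/\mf z$ is $e^{\omega(q)}$. Since $Y\mapsto\|\ad Y\|$ is a norm on $\mf u/\mf z$, we can choose $Y$ with $N(Y)\ge ce^{\omega(q)}$.
\end{proof}

Fix $R_0\ge1$ such that $B(g,2)\subset\Omega_R$ whenever $R\ge\omega(g)+R_0$.

\begin{lemma}\label{lem:DG}
There are $c,C>0$ such that for all $t\ge1$,
\begin{align}
\pi^R_t(e,g)&\le Ce^{-\sigma(g)/2}e^{-c\,d_R(g)^2/t}&&\text{if }R\ge\omega(g)+R_0,\label{eq:DGa}\\
\pr_e\big(t<\tau_R,\ d_R(\xi_t)\ge T\big)&\le Ce^{-T}&&\text{if }R\ge R_0,\ T\ge Ct.\label{eq:DGb}
\end{align}
\end{lemma}

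\begin{proof}
Let $R\ge R_0$, and let $F\subset\Omega_R$ be a bounded Borel set on which $d_R\ge D$, where $0\le D<\infty$. The function $f=\min\{d_R,D\}$ is bounded and locally $1$-Lipschitz on $\Omega_R$, so $\sum_i|X_if|^2\le1$ almost everywhere. By the usual energy estimate of Gaffney and Davies \cite{Dav}, the killed semigroup satisfies $\|e^{-\theta f}P^R_se^{\theta f}\|_{L^2(m)\to L^2(m)}\le e^{\theta^2s}$. Since $f\le1$ on $B(e,1)$, optimization in $\theta\ge0$ gives
\[
\int_{B(e,1)}P^R_{t+1}\mathbf 1_F\,dm\le C\,m(F)^{1/2}\exp\Big(-\frac{(D-1)_+^2}{4(t+1)}\Big).
\]
Together with \eqref{eq:harnack}, this yields
\begin{equation}\label{eq:DG}
\pr_e(\xi_t\in F,\ t<\tau_R)\le C\,m(F)^{1/2}e^{-cD^2/t}.
\end{equation}

For \eqref{eq:DGa}, use \eqref{eq:harnack} in the second variable to get $e^{\sigma(g)}\pi_t^R(e,g)\le C\pr_e(\xi_{t+1}\in B(g,1),\,t+1<\tau_R)$. Then apply \eqref{eq:DG}, noting that $d_R\ge d_R(g)-1$ on $B(g,1)$.

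For \eqref{eq:DGb}, note that $d_R(\xi_t)<\infty$ when $t<\tau_R$, by Chow's theorem. The sets $\{T+j\le d_R<T+j+1\}$, $j=0,1,\dots$, have measure at most $Ce^{C(T+j)}$. It remains to sum \eqref{eq:DG} over them.
\end{proof}

\begin{lemma}\label{lem:slab}
In class B we have $\pr_x(\tau_R>t)\le2e^{-ct/R^2}$ for all $x\in G$, $t>0$ and $R\ge1$.
\end{lemma}

\begin{proof}
Take a relation $\sum_i\theta_i\alpha_i=0$ between nonzero roots, with all $\theta_i>0$. It gives $-\alpha_1\le C\omega$, so $|\alpha_1|\le CR$ on $\Omega_R$. By \eqref{eq:G3}, $\sup_x\pr_x(\tau_R>C'R^2)\le1/2$ for a large constant $C'$. The claim follows from the Markov property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:upper}]
Let $t\ge2$. We multiply the bounds of Lemma \ref{lem:spread} for $\pi_t(e,g)$ and $\pi_t(g,e)$. By \eqref{eq:pi} we obtain $u_t(g)^2\le Ce^{-\omega^*(g)}$. So there is a constant $C_1$ such that the number $\Theta=\Theta(t,g)$ defined by $u_t(g)=C_1e^{-\Theta}$ satisfies
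\[
\Theta\ge1+\omega^*(g)/2 .
\]
We have to show that $\Phi(t,g)\le C\Theta$. Note that $|\sigma(g)|\le C\Theta$, and therefore $\pi_t(e,g)\ge e^{-C_2\Theta}$.

Let $R=C_3\Theta$, with $C_3$ so large that $R\ge\omega(g)+R_0$. By the strong Markov property,
\[
\pi_t(e,g)=\pi^R_t(e,g)+\ex_e\big[\pi_{t-\tau_R}(\xi_{\tau_R},g);\ \tau_R<t\big].
\]
At the point $\xi_{\tau_R}$ some root equals $R$, and $d(\xi_{\tau_R},g)\ge1$. By Lemma \ref{lem:spread}, the expectation is at most $Ce^{-\sigma(g)+\omega(g)-R}$. This is less than $\frac12e^{-C_2\Theta}$ if $C_3$ is large enough. Thus
\begin{equation}\label{eq:half}
\pi^R_t(e,g)\ge\tfrac12e^{-C_2\Theta}.
\end{equation}
Comparing with \eqref{eq:DGa}, we get
\[
|g|^2/t\le d_R(g)^2/t\le C\Theta .
\]

Next, $p_t(e,g)^2\le p_t(e,e)p_t(g,g)$ gives $u_t(g)\le u_t(e)$. By \eqref{eq:harnack} and \eqref{eq:G3},
\[
u_t(e)\le C\,\pr_e\big(\xi_{t+1}\in B(e,1)\big)\le Ct^{-1/2}.
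\]
Hence $\log(2+t)\le C\Theta$. It follows that $\log(2+d_R(g))\le C\Theta$, and Lemma \ref{lem:coord} gives $\ell(g)\le C\Theta$. This finishes the proof in class NB.

In class B, Lemmas \ref{lem:spread} and \ref{lem:slab} also give
\[
\pi^R_t(e,g)\le\pr_e(\tau_R>t/2)\,\sup_x\pi_{t/2}(x,g)\le Ce^{-\sigma(g)}e^{-ct/R^2}.
\]
So $t/R^2\le C\Theta$ by \eqref{eq:half}. For our choice of $R$, every term in \eqref{eq:Phi} is now at most $C\Theta$.
\end{proof}

\section{The proof of the lower bound}\label{sec:lower}

In this section $M=E\backslash\tG=(Q/E)\times K$, and $\bar x$ is the image of $x\in\tG$. Subsection \ref{subsec:quot} applies to $M$. Horizontal curves lift from $M$ to $\tG$, so
\[
\bar d(\bar x,\bar y)=\inf_{\eta\in E}d(x,\eta y).
\]
The roots vanish on $E$ and define Lipschitz functions on $M$. We start with a form of the classical chaining argument.

\begin{lemma}\label{lem:tube}
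There are constants $C_*,C$ with the following property. Let $\rho:[0,t]\to(0,\infty)$ be such that $\rho^2$ is $1$-Lipschitz and $I:=\int_0^t\rho^{-2}\ge1$. Let $\gamma:[0,t]\to M$ satisfy $\bar d(\gamma(s),\gamma(s'))\le\int_s^{s'}\rho^{-1}$ for $s<s'$. Then
\[
\pr_{\gamma(0)}\big(\bar d(\bar\xi_s,\gamma(s))\le C_*\rho(s)\ \text{ for all }s\le t\big)\ge e^{-CI}.
\]
\end{lemma}

\begin{proof}
Divide $[0,t]$ into $\lceil I\rceil$ intervals $[t_{j-1},t_j]$ on which $\rho^{-2}$ has the same integral. This integral lies in $[1/2,1]$. Put $r_j=\rho(t_j)$. Since $|(\log\rho^2)'|\le\rho^{-2}$, we have $r_j^2/3\le\rho^2\le3r_j^2$ on the $j$-th interval. Consequently $r_j^2/6\le t_j-t_{j-1}\le3r_j^2$, and $\bar d(\gamma(s),\gamma(t_j))\le2r_j$ on this interval.

Any $x\in B(\gamma(t_{j-1}),r_{j-1})$ is within $4r_j$ of $\gamma(t_j)$. Start the process at such a point at time $t_{j-1}$. By \eqref{eq:G1} and \eqref{eq:G2}, there are $c',C'>0$ such that, with probability at least $c'$, it stays within $C'r_j$ of $x$ until time $t_j$ and is then in $B(\gamma(t_j),r_j)$. We conclude by the Markov property.
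\end{proof}

In class NB the origin can be separated from the convex hull of the nonzero roots. We fix $A\in\mf c$ with
\[
\alpha(\exp A)\le-1\qquad\text{for all roots }\alpha\ne0 .
\]
All eigenvalues of $\ad A$ on $\mf e$ then have negative real part. In particular,
\begin{equation}\label{eq:inj}
\|W\|\le C\|[A,W]\|\le C\|\ad W\|,\qquad W\in\mf e\qquad\text{(class NB)}.
\end{equation}

\begin{lemma}\label{lem:curve}
In class NB there are $c,C>0$ with the following property. For $g\in\tG$ and $S\ge C(1+|g|)$ there is a $1$-Lipschitz curve $\gamma_0:[0,S]\to M$ from $\bar e$ to $\bar g$ such that
\[
\alpha(\gamma_0(v))\le\omega(g)+C-c\min\{v,S-v\}\qquad\text{for all $v$ and all roots }\alpha\ne0 .
\]
\end{lemma}

\begin{proof}
Let $g=qk$, and let $q(s)k(s)$ be a geodesic from $e$ to $g$. Let $H\ge C_0(1+|g|)$, where $C_0$ is large. We construct three curves. Throughout, $\alpha$ is a nonzero root.

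The first one is $v\mapsto\exp(vA)$, $0\le v\le H$, on which $\alpha\le-v$. The third one is $v\mapsto q\exp(vA)k$, run backwards from $v=H$ to $v=0$. On it $\alpha\le\omega(g)-v$. Both have bounded Riemannian speed. We replace them by horizontal curves of bounded speed, at bounded distance from them and with the same endpoints, and project to $M$.

For the second one, let $\Gamma\subset M$ be the image of the path $q(s)\exp(HA)k(s)$. It is connected, and it joins the end of the first curve to the start of the third. Since $|q(s)|+|k(s)|\le C(1+|g|)$, it lies in $B(\bar e,CH)$. On $\Gamma$ we have $\alpha\le C|g|-H\le-H/2$. Fix $\kappa>0$, depending only on the Lipschitz constants of the roots, such that $\alpha\le-H/4$ within distance $\kappa H$ of $\Gamma$. By volume doubling, $\Gamma$ is covered by a bounded number of balls of radius $\kappa H$ centred on $\Gamma$. Passing through a chain of distinct intersecting balls, we join the ends of $\Gamma$ by a curve of length at most $CH$ on which $\alpha\le-H/4$.

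All three curves can thus be parametrized by $[0,H]$ with speed at most a constant $C_1$. We take $H=S/(3C_1)$, slow the curves down by the factor $C_1$ and concatenate them.
\end{proof}

In both classes we have $\Phi(t,g)\ge1$ and $\log(2+t)\le C\Phi(t,g)$. In class B this is because $R+t/R^2\ge t^{1/3}$.

\begin{lemma}\label{lem:guide}
Let $g\in\tG$, $t\ge1$ and $\Phi=\Phi(t,g)$. The diffusion on $\tG$ satisfies
\[
\pr_e\big(t<\tau_{C\Phi},\ \ \bar d(\bar\xi_t,\bar g)\le C\Phi\big)\ge e^{-C\Phi}.
\]
\end{lemma}

\begin{proof}
\emph{Class B.} Choose $R\ge1$ with
\begin{equation}\label{eq:R}
R+t/R^2+d_R(g)^2/t\le2\Phi ,
\end{equation}
and put $D=d_R(g)+1$. Let $\gamma:[0,t]\to M$ be the projection of a curve of speed at most $D/t$ from $e$ to $g$ in $\Omega_R$. Apply Lemma \ref{lem:tube} with the constant function $\rho=\min\{R,\,t/D,\,\sqrt t\}$. Then $I=\max\{t/R^2,\,D^2/t,\,1\}\le C\Phi$. On the event of that lemma, $\omega(\xi_s)\le CR$ for all $s\le t$, and $\bar d(\bar\xi_t,\bar g)\le C_*R$.

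\emph{Class NB.} Put $D=|g|+\sqrt t$ and $w(s)=\sqrt{1+\min\{s,t-s\}}$. For a small constant $\varepsilon\in(0,1)$ let
\[
\rho(s)=\varepsilon\min\{w(s),\,t/D\},\qquad v(s)=\int_0^s\rho^{-1},\qquad S=v(t).
\]
Then $\rho^2$ is $1$-Lipschitz, and
\[
1\le D^2/t\le I\le\varepsilon^{-2}\big(2\log(1+t)+D^2/t\big)\le C\varepsilon^{-2}\Phi .
\]
Since $S\ge D/\varepsilon\ge(1+|g|)/\varepsilon$, Lemma \ref{lem:curve} provides a curve $\gamma_0$ if $\varepsilon$ is small. We apply Lemma \ref{lem:tube} to $\gamma(s)=\gamma_0(v(s))$. Observe that $\min\{v(s),S-v(s)\}\ge2\varepsilon^{-1}(w(s)-1)$. So on the event of that lemma, for $s\le t$ and $\alpha\ne0$,
\[
\alpha(\xi_s)\le\omega(g)+C-2c\,\varepsilon^{-1}\big(w(s)-1\big)+C\varepsilon\,w(s),
\]
with $c,C$ independent of $\varepsilon$. We fix $\varepsilon$ with $C\varepsilon\le2c/\varepsilon$. Then $\omega(\xi_s)\le\omega(g)+2C\le C'\Phi$ for $s\le t$, and $\bar d(\bar\xi_t,\bar g)\le C_*$.
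\end{proof}

The next lemma is the main step. It shows that a confined path which ends near $g$ modulo $E$ typically ends near $g$ in the group itself.

\begin{lemma}\label{lem:ball}
Let $g\in G$, $t\ge1$ and $\Phi=\Phi(t,g)$. Then $\pr_e\big(d(\xi_t,g)\le C\Phi\big)\ge e^{-C\Phi}$.
\end{lemma}

\begin{proof}
Lifting an almost minimizing curve, we find a lift $\tilde g$ with $\Phi(t,\tilde g)\le2\Phi(t,g)$. The covering map does not increase distances, and it maps the diffusion on $\tG$ to the one on $G$. So we may assume that $G=\tG$.

Let $R'=C\Phi\ge R_0$ be a level for which Lemma \ref{lem:guide} holds, and let $T=C'(t+\Phi)$. If $C'$ is large, then by \eqref{eq:DGb} the event $\{t<\tau_{R'},\ d_{R'}(\xi_t)\ge T\}$ has probability at most half of the lower bound in that lemma. Hence, with probability at least $e^{-C\Phi}$, the point $x=\xi_t$ satisfies
\[
d_{R'}(x)<T\qquad\text{and}\qquad d(x,\eta g)\le C\Phi\quad\text{for some }\eta=\exp W,\ W\in\mf e .
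\]
It suffices to show that these conditions imply $d(g,\eta g)\le C\Phi$.

Adding a geodesic from $x$ to $\eta g$, we see that
\begin{equation}\label{eq:etag}
d_{C\Phi}(\eta g)\le T+C\Phi\le e^{C\Phi}.
\end{equation}
We claim that $\|W\|\le e^{C\Phi}$.

In class B we also have $d_{2\Phi}(g)\le\sqrt{2t\Phi}\le e^{C\Phi}$, by \eqref{eq:R}. By Lemma \ref{lem:coord}, both $W(\eta g)$ and $W(g)$ have norm at most $e^{C\Phi}$. The claim follows from the identity $\eta=\exp W(\eta g)\exp(-W(g))$ in the nilpotent group $U$.

In class NB we use $\omega^*(\eta g)=\omega^*(g)\le\ell(g)\le\Phi$. By \eqref{eq:etag} and Lemma \ref{lem:coord}, $\ell(\eta)\le\ell(\eta g)+\ell(g)\le C\Phi$. The claim follows from \eqref{eq:unip} and \eqref{eq:inj}.

Finally, write $g=qk$. Then $g^{-1}\eta g=k^{-1}\exp(W')k$, where $W'=\Ad(q^{-1})W\in\mf e$ and $\|W'\|\le e^{\ell(g)}\|W\|\le e^{C\Phi}$. Conjugation by $k$ is a Riemannian isometry. So Lemma \ref{lem:dist} gives $d(g,\eta g)\le C(1+|\exp W'|)\le C\Phi$.
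\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
Let $t\ge2$ and $\Phi=\Phi(t,g)$. If $|g|\ge t$, then $t+|g|^2/t\le2\Phi$, and the claim follows from \eqref{eq:local}.

Let $|g|\le t$. Then $\Phi\le Ct$. In class B this is seen by taking $R=C(|g|+t^{1/3})$, for which $d_R(g)=|g|$. Put $s=\min\{\Phi,t/2\}$. Then $s\ge1$, $s\asymp\Phi$ and $\Phi(t-s,g)\le2\Phi$.

If $d(x,g)\le C\Phi$, then $|\sigma(x)|+|\sigma(g)|\le C'\Phi$, and \eqref{eq:local} and \eqref{eq:pi} give $\pi_s(x,g)\ge e^{-C''\Phi}$. By Lemma \ref{lem:ball} at time $t-s$,
\[
\pi_t(e,g)=\ex_e\big[\pi_s(\xi_{t-s},g)\big]\ge e^{-C''\Phi}\,\pr_e\big(d(\xi_{t-s},g)\le C\Phi\big)\ge e^{-C'''\Phi}.
\]
Using \eqref{eq:pi} once more, we obtain $u_t(g)\ge e^{-C\Phi}$.
\end{proof}

\section{Applications, examples and earlier results}\label{sec:appl}

\subsection{Homogeneous Riemannian manifolds}
Let $\mathcal M$ be a connected homogeneous Riemannian manifold of exponential volume growth, and let $G$ be the identity component of its isometry group. The stabilizer $G_o$ of a point $o$ is compact. Give $G$ a left-invariant and right-$G_o$-invariant metric for which $g\mapsto go$ is a Riemannian submersion. Let $X_1,\dots,X_n$ be an orthonormal basis of $\mf g$.

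\begin{corollary}
Let $p^{\mathcal M}_t$ be the heat kernel of the Laplace--Beltrami operator of $\mathcal M$, and let $\lambda_{\mathcal M}$ be the bottom of its spectrum. For all $t\ge2$ and $g\in G$,
\[
e^{-\lambda_{\mathcal M}t-C\Phi(t,g)}\le p^{\mathcal M}_t(o,go)\le Ce^{-\lambda_{\mathcal M}t-c\Phi(t,g)} .
\]
\end{corollary}

\begin{proof}
The nonnegative Laplace--Beltrami operator of $G$ is $\delta^{1/2}(L+b)\delta^{-1/2}$, with the constant $b=\frac14\sum_i(X_i\log\delta)^2$. By \eqref{eq:h}, its heat kernel with respect to the Riemannian volume is $e^{-bt}h_t(x^{-1}y)$, up to normalization. The fibres of the submersion are totally geodesic, so
\[
p^{\mathcal M}_t(o,go)=c\,e^{-bt}\int_{G_o}h_t(gy)\,dy .
\]
For $y\in G_o$ we have $|y|\le C$ and $d_{R+C}(gy)\le d_R(g)+C$. Hence $\Phi(t,gy)\asymp\Phi(t,g)$, and the two theorems give the bounds with $\lambda+b$ in place of $\lambda_{\mathcal M}$. Taking $g=e$ and $t\to\infty$ shows that these numbers are equal.
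\end{proof}

\subsection{Green functions}
Let $\mathcal G(g)=\int_0^\infty e^{\lambda t}h_t(g)\,dt$. Every amenable unimodular group of exponential growth is of class B and has $\lambda=0$. For these groups $\mathcal G$ is the usual Green function.

\begin{corollary}\label{cor:green}
Let $G$ be of class B, and put
\[
\Psi(g)=\ell(g)+\inf_{R\ge1}\Big(R+\frac{d_R(g)}{R}\Big).
\]
Then $e^{-C\Psi(g)}\le\mathcal G(g)\le Ce^{-c\Psi(g)}$ for $|g|\ge1$.
\end{corollary}

\begin{proof}
Since $t/R^2+d_R^2/t\ge2d_R/R$, we have $2\Phi(t,g)\ge\Psi(g)+t^{1/3}$. Theorem \ref{th:upper} thus bounds the integral over $t\ge2$. The integral over $t\le2$ is bounded by \eqref{eq:local}, because $\Psi(g)\le C|g|$. For the lower bound, choose $R$ almost minimizing in $\Psi$. For $2\le t-R\,d_R(g)\le3$ we have $\Phi(t,g)\le C\Psi(g)$, and we apply Theorem \ref{th:lower}.
\end{proof}

\subsection{Examples}
In class NB the function $\Phi$ is already explicit. This class contains all noncompact semisimple groups, with finite or infinite centre, and their Iwasawa subgroups $NA$. We therefore concentrate on class B.

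\begin{example}[\textbf{Groups with a product estimate}]\label{ex:product}
Let $G$ be of class B. Suppose that for some $A\in\mf c$ the operator $\ad A|_{\mf u}$ has no eigenvalue on the imaginary axis. This holds for $\mathrm{SL}_j(\R)\ltimes\R^j$, $j\ge2$, and for $\mathrm{Sol}\times\R^j$. Then
\begin{equation}\label{eq:product}
\Phi(t,g)\asymp t^{1/3}+\ell(g)+|g|^2/t .
\end{equation}

Only the upper bound needs a proof. We pass to a lift of $g$ of the same length and put $R_1=\ell(g)+\log(2+|g|)$. Our assumption gives $\mf u=\mf e$ and the inequality in \eqref{eq:inj}. Projecting to $Q/U$, we get $\|Y(g)\|\le C|g|$. So \eqref{eq:expY} gives $\ell(\exp W(g))\le CR_1$, and then $|\exp W(g)|\le CR_1$ by \eqref{eq:unip} and Lemma \ref{lem:dist}.

Now follow a geodesic to $\exp W(g)$, then the curve $\exp W(g)\exp(sY(g))$, and then a translate of the $K$-component of a geodesic from $e$ to $g$. This shows that $d_R(g)\le C(1+|g|)$ for $R\ge CR_1$. It remains to take $R=C(R_1+t^{1/3})$ and to note that $\log(2+|g|)\le C(t^{1/3}+|g|^2/t)$.
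\end{example}

\begin{example}[\textbf{Non-Gaussian exponents}]\label{ex:anomalous}
Fix $j\ge1$. Let $\mf g$ have the basis $A,Y_0,\dots,Y_j,V_+,V_-$, whose only nonzero brackets are
\[
[A,V_\pm]=\pm V_\pm,\qquad[A,Y_i]=Y_{i+1}\quad(0\le i<j).
\]
Let $G=\R^{j+3}\rtimes\R$ be the simply connected group, and let $L$ be defined by this basis. The group is solvable and unimodular, and $\lambda=0$. At the point $\exp W\exp(aA)$, $W\in\R^{j+3}$, the roots are $0$ and $\pm a$. So $\Omega_R=\{|a|<R\}$. Consider the central elements $g_r=\exp(r^{j+1}Y_j)$, $r\ge1$. We have $\ell(g_r)=0$, and we claim that
\begin{equation}\label{eq:dR}
d_R(g_r)\asymp r+r^{j+1}/R^{j},\qquad R\ge1 .
\end{equation}

Along a curve of unit speed, the $Y_j$-coordinate of $W$ changes at a rate at most $C(1+|a|)^j$. So a curve of length $T$ from $e$ to $g_r$ in $\Omega_R$ satisfies $r^{j+1}\le CT(1+\min\{R,T\})^j$. This is the lower bound. For the upper bound put $b=\min\{R,r\}/(j+1)$ and use the identity
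\[
\sum_{i=0}^j(-1)^{j-i}\binom ji e^{ib\ad A}Y_0=b^jY_j .
\]
It shows that $g_r$ is reached by visiting the levels $a=ib$, moving there along $\pm Y_0$ for the length $\binom ji r^{j+1}b^{-j}$, and returning to $a=0$. This proves \eqref{eq:dR}.

In particular $|g_r|\asymp r$. Optimizing in $R$, we obtain
\[
\Phi(t,g_r)\asymp t^{1/3}+\Big(\frac{r^{2j+2}}{t}\Big)^{\frac1{2j+1}}+\frac{r^2}{t},\qquad\qquad\Psi(g_r)\asymp r^{\frac{j+1}{j+2}} .
\]
The middle term of $\Phi$ dominates when $t^{(j+2)/(3j+3)}\ll r\ll t$. So \eqref{eq:product} fails, and $d_R(g)$ cannot be replaced by $|g|$ in \eqref{eq:Phi}. The case $j=1$ is the example from the introduction. By Corollary \ref{cor:green}, the Green functions of these groups decay along the centre like stretched exponentials, with exponents $2/3,\,3/4,\,4/5,\dots$
\end{example}

\begin{remark}\label{rem:old}
Combining the diagonal decay with a Gaussian factor, as in \cite{Mus,Dun}, bounds $e^{\lambda t}h_t(g)$ by $Ct^{-\nu}e^{-c|g|^2/t}$ in class NB and by $Ce^{-ct^{1/3}-c|g|^2/t}$ in class B. Such bounds cannot be reversed. Indeed, let $g=\exp(\sqrt t\,Y)$, where $Y\in\mf q$ and $\alpha(\exp Y)\ne0$ for some root. Then $|g|^2/t$ is bounded, while Theorem \ref{th:upper} gives $e^{\lambda t}h_t(g)\le Ce^{-c\sqrt t}$.

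On the other hand, our constants are not explicit. In class NB we do not recover the exact power of $t$ on the diagonal, for which we refer to Varopoulos \cite{VarIII,VarBook}. For the operators treated in \cite{DM,ADY,AJ,AO}, the estimates of those papers are finer than ours.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ale} G. Alexopoulos, A lower estimate for central probabilities on polycyclic groups, \emph{Canad. J. Math.} 44 (1992), 897--910.

\bibitem{ADY} J.-Ph. Anker, E. Damek, C. Yacoub, Spherical analysis on harmonic $AN$ groups, \emph{Ann. Scuola Norm. Sup. Pisa} 23 (1996), 643--679.

\bibitem{AJ} J.-Ph. Anker, L. Ji, Heat kernel and Green function estimates on noncompact symmetric spaces, \emph{Geom. Funct. Anal.} 9 (1999), 1035--1091.

\bibitem{AO} J.-Ph. Anker, P. Ostellari, The heat kernel on noncompact symmetric spaces, in: \emph{Lie Groups and Symmetric Spaces}, Amer. Math. Soc. Transl. Ser. 2, vol. 210 (2003), 27--46.

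\bibitem{BK} M. Baraniewicz, K. Kaleta, Integral kernels of Schr\"odinger semigroups with nonnegative locally bounded potentials, arXiv preprint, 2023.

\bibitem{BBK} M. T. Barlow, R. F. Bass, T. Kumagai, Stability of parabolic Harnack inequalities on metric measure spaces, \emph{J. Math. Soc. Japan} 58 (2006), 485--519.

\bibitem{Bon} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, \emph{Ann. Inst. Fourier} 19 (1969), 277--304.

\bibitem{BW} S. Brofferio, W. Woess, Green kernel estimates and the full Martin boundary for random walks on lamplighter groups and Diestel--Leader graphs, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 41 (2005), 1101--1123.

\bibitem{CSC} T. Coulhon, L. Saloff-Coste, Vari\'et\'es riemanniennes isom\'etriques \`a l'infini, \emph{Rev. Mat. Iberoam.} 11 (1995), 687--726.

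\bibitem{Dav} E. B. Davies, Heat kernel bounds, conservation of probability and the Feller property, \emph{J. Anal. Math.} 58 (1992), 99--119.

\bibitem{DM} E. B. Davies, N. Mandouvalos, Heat kernel bounds on hyperbolic space and Kleinian groups, \emph{Proc. London Math. Soc.} 57 (1988), 182--208.

\bibitem{Dun} N. Dungey, Properties of centered random walks on locally compact groups and Lie groups, \emph{Rev. Mat. Iberoam.} 23 (2007), 587--634.

\bibitem{Gui73} Y. Guivarc'h, Croissance polynomiale et p\'eriodes des fonctions harmoniques, \emph{Bull. Soc. Math. France} 101 (1973), 333--379.

\bibitem{Gui80} Y. Guivarc'h, Sur la loi des grands nombres et le rayon spectral d'une marche al\'eatoire, \emph{Ast\'erisque} 74 (1980), 47--98.

\bibitem{Heb} W. Hebisch, On heat kernels on Lie groups, \emph{Math. Z.} 210 (1992), 593--605.

\bibitem{Jen} J. W. Jenkins, Growth of connected locally compact groups, \emph{J. Funct. Anal.} 12 (1973), 113--127.

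\bibitem{Jer} D. Jerison, The Poincar\'e inequality for vector fields satisfying H\"ormander's condition, \emph{Duke Math. J.} 53 (1986), 503--523.

\bibitem{Mus} S. Mustapha, Gaussian estimates for heat kernels on Lie groups, \emph{Math. Proc. Cambridge Philos. Soc.} 128 (2000), 45--64.

\bibitem{NSW} A. Nagel, E. M. Stein, S. Wainger, Balls and metrics defined by vector fields I, \emph{Acta Math.} 155 (1985), 103--147.

\bibitem{Osi} D. V. Osin, Exponential radicals of solvable Lie groups, \emph{J. Algebra} 248 (2002), 790--805.

\bibitem{Rev} D. Revelle, Heat kernel asymptotics on the lamplighter group, \emph{Electron. Commun. Probab.} 8 (2003), 142--154.

\bibitem{SC90} L. Saloff-Coste, Analyse sur les groupes de Lie \`a croissance polyn\^omiale, \emph{Ark. Mat.} 28 (1990), 315--331.

\bibitem{SC92} L. Saloff-Coste, A note on Poincar\'e, Sobolev, and Harnack inequalities, \emph{Int. Math. Res. Not.} 1992, no. 2, 27--38.

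\bibitem{Stu} K.-T. Sturm, Analysis on local Dirichlet spaces III. The parabolic Harnack inequality, \emph{J. Math. Pures Appl.} 75 (1996), 273--297.

\bibitem{Var88} N. Th. Varopoulos, Analysis on Lie groups, \emph{J. Funct. Anal.} 76 (1988), 346--410.

\bibitem{Var90} N. Th. Varopoulos, Small time Gaussian estimates of heat diffusion kernels II, \emph{J. Funct. Anal.} 93 (1990), 1--33.

\bibitem{Var96} N. Th. Varopoulos, Analysis on Lie groups, \emph{Rev. Mat. Iberoam.} 12 (1996), 791--917.

\bibitem{VarIII} N. Th. Varopoulos, Diffusion on Lie groups III, \emph{Canad. J. Math.} 48 (1996), 641--672.

\bibitem{VarBook} N. Th. Varopoulos, \emph{Potential Theory and Geometry on Lie Groups}, Cambridge University Press, 2020.

\bibitem{VSC} N. Th. Varopoulos, L. Saloff-Coste, T. Coulhon, \emph{Analysis and Geometry on Groups}, Cambridge University Press, 1992.

\end{thebibliography}

\end{document}
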